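\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\bR}{\overline{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\flip}{(1\,2)}
\newcommand{\qloop}{U_q(L\g)}
\newcommand{\End}{\operatorname{End}}
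\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}

\title{The rational $R$--matrix of the Yangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra. We attach a rational solution of the quantum Yang--Baxter equation to every finite--dimensional representation of the Yangian $Y_\hbar(\g)$, irreducible or not. These solutions are natural and unitary, and satisfy Drinfeld's cabling identities. This answers a question of Gautam, Toledano Laredo and Wendlandt. The main step is a Harish-Chandra isomorphism which computes the centre of the category of finite--dimensional representations. The divergent part of the universal $R$--matrix turns out to be central. We then classify all commutativity constraints, whether rational, meromorphic or formal, by the solutions of a system of scalar equations. In particular, we construct a unitary meromorphic braiding, and show that translation invariance is the only obstruction to rationality. The centre and a rational $R$--matrix are also obtained for the quantum loop algebra, when $q$ is not a root of unity.
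\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}\label{ss:drinfeld}

Let $\g$ be a complex simple Lie algebra, $\hbar\in\C^\times$, and $\cC$ the category of finite--dimensional representations of the Yangian $Y=Y_\hbar(\g)$. Write $M(a)$ for the pull--back of $M\in\cC$ by the shift automorphism $\tau_a$. In \cite{D1}, Drinfeld constructed the universal $R$--matrix
\[\RR(s)=1+\hbar\,\Omega_\g\, s^{-1}+\cdots\in Y^{\otimes 2}[[s^{-1}]].\]
Its evaluations $X_{M,N}(s)=\RR_{M,N}(s)$ are natural in $M,N\in\cC$, and have the following properties.
\begin{enumerate}
\item[(I)] \emph{Intertwining.} $\flip\circ X_{M,N}(s):M(s)\otimes N\to N\otimes M(s)$ is $Y$--linear.
\item[(C)] \emph{Cabling.}
\begin{align*}
X_{M_1\otimes M_2,N}(s)&=X_{M_1,N}(s)\,X_{M_2,N}(s),\\
X_{M,N_1\otimes N_2}(s)&=X_{M,N_2}(s)\,X_{M,N_1}(s).
\end{align*}
\item[(U)] \emph{Unitarity.} $X_{M,N}(s)^{-1}=\flip\circ X_{N,M}(-s)\circ\flip$.
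\item[(T)] \emph{Translation.} $X_{M(a),N(b)}(s)=X_{M,N}(s+a-b)$ for $a,b\in\C$.
\item[(YB)] \emph{The quantum Yang--Baxter equation.} On any $M_1\otimes M_2\otimes M_3$,
\[X_{12}(s_1)X_{13}(s_1+s_2)X_{23}(s_2)=X_{23}(s_2)X_{13}(s_1+s_2)X_{12}(s_1).\]
\end{enumerate}
The series $\RR_{M,N}(s)$ usually diverges. When $M$ and $N$ are irreducible, it is the product of a rational function and a scalar series \cite[Thm.~4]{D1}. Discarding the scalar gives a rational solution of (YB).

\subsection{}

For reducible representations, the divergence cannot in general be absorbed by a scalar. Maulik and Okounkov \cite{MO} obtained rational solutions on the representations which come from quiver varieties. Arbitrary representations were studied by Gautam, Toledano Laredo and Wendlandt \cite{GTLW}. They resummed $\RR_{M,N}(s)$ to two meromorphic functions $\RR^{\uparrow}_{M,N}(s)$ and $\RR^{\downarrow}_{M,N}(s)$, each of which has all the above properties except (U). They also found a rational intertwiner for each pair $M,N$, but it was not known to satisfy (YB). Finally, they proved for $\g=\mathfrak{sl}_2$ that no natural rational family satisfies (I), (C) and (T).

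This led them to ask whether rational solutions of (YB) can be defined consistently on all of $\cC$ \cite[\S1.3]{GTLW}.

\subsection{}\label{ss:A}

We show that they can. Let $K$ be a field containing $\C(s)$. A \emph{natural intertwiner} over $K$ is a family $X_{M,N}\in\End(M\otimes N)\otimes K$ which is natural in $M,N\in\cC$ and satisfies (I). We call it a \emph{constraint} if it is invertible and satisfies (C). It is \emph{rational} if $K=\C(s)$, and \emph{meromorphic} if $K$ is the field of meromorphic functions on $\C$.

\begin{thm}\hfill
\begin{enumerate}
\item For every $n\geq 1$, there is a rational constraint $\sfR$ which satisfies {\rm(U)} and {\rm(YB)}, and is such that, for all $M,N\in\cC$,
\[\RR_{M,N}(s)=\sfR_{M,N}(s)\cdot\varrho_{M,N}(s),\]
where $\varrho_{M,N}(s)=1+O(s^{-n-1})$ commutes with the action of $Y\otimes Y$.
\item No invertible, rational natural intertwiner satisfies {\rm(T)}.
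\end{enumerate}
\end{thm}

Thus $\sfR$ retains the $1$--jet of $\RR$ and every property listed in \ref{ss:drinfeld} except (T), and (T) alone already excludes rationality.

Part (1) is compatible with the non--existence theorem \cite[Thm.~7.3]{GTLW}. The cabling identities in that theorem involve the shifted tensor products $M_1(a)\otimes M_2$, and amount to (C) together with (T). The summary in \cite[\S1.3]{GTLW}, which quotes only (C), has to be read in this sense.

\subsection{}\label{ss:B}

Theorem \ref{ss:A} rests on a computation of the centre $Z=\End(\operatorname{id}_\cC)$ of the category $\cC$. Let $\cP$ be the free abelian group on symbols $\omega_{i,a}$, which label the fundamental representations $V_i(a)$. Let $\cQ\subset\cP$ be the subgroup generated by the loop roots $\alpha_{i,a}$ (see \ref{ss:weights}), and set $\Xi=\cP/\cQ$.

\begin{thm}
The centre $Z$ is canonically isomorphic to the dual algebra of the Hopf algebra $\cH$ of regular functions on the group $\Hom(\Xi,\C[[x]]^\times)$.
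\end{thm}

In particular, $Z$ is a product, indexed by $\Xi$, of rings of power series in infinitely many variables. Like that of Harish-Chandra, the isomorphism is given by the action on highest weight vectors (Theorem \ref{ss:HC}).

\subsection{}\label{ss:C}

Knowing $Z$, one can classify constraints. Let $x,y$ be formal variables. A constraint $X$ acts on the highest weight vector of $V_i(a+x)\otimes V_j(b+y)$ by a scalar $\sigma_X(\omega_{i,a},\omega_{j,b})\in K[[x,y]]^\times$. Extend $\sigma_X$ bimultiplicatively to $\cP\times\cP$, and call it the \emph{symbol} of $X$. Let $\xi_i^\pi(u)$ be the rational functions attached to $\pi\in\cP$ by \eqref{eq:xi}.

\begin{thm}\hfill
\begin{enumerate}
\item The map $X\mapsto\sigma_X$ is a bijection between constraints over $K$ and bimultiplicative maps $\sigma:\cP\times\cP\to K[[x,y]]^\times$ such that, for all $i,a,\pi$,
\begin{equation}\label{eq:boot}
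\sigma(\alpha_{i,a},\pi)=\xi_i^\pi(a+s+x-y),\qquad
\sigma(\pi,\alpha_{i,a})=\xi_i^\pi(a-s-x+y)^{-1}.
\end{equation}
\item Every natural intertwiner over $K$ is the product of $\sfR$ and the central operator attached to a unique bilinear form $\cH\otimes\cH\to K$. Every meromorphic natural intertwiner satisfies {\rm(YB)}.
\end{enumerate}
\end{thm}

The functions $\RR^{\uparrow}$ and $\RR^{\downarrow}$ correspond to two solutions of \eqref{eq:boot} in terms of Gamma functions. A third solution gives a single meromorphic resummation of $\RR(s)$ which has all five properties of \ref{ss:drinfeld} (Theorem \ref{ss:unitary}). The category $\cC$ is therefore meromorphically symmetric.

\subsection{}

The proofs start from the fact that every object of $\cC$ is a subquotient of a direct sum of tensor products of infinitesimally shifted fundamental representations (Theorem \ref{ss:gen}). These tensor products are generically irreducible, so central elements and natural intertwiners are determined by scalars. To see which scalars occur, we construct central elements by pairing the logarithmic derivatives of the commuting fields of $Y$ with solutions of a linear difference equation.

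The same argument gives the centre, and a rational $R$--matrix, for the quantum loop algebra (Theorem \ref{ss:qloop}).

\subsection{}

The idempotents of $Z$ were known. For quantum loop algebras, the blocks were determined by Etingof--Moura \cite{EM}, who obtained central characters from the double braiding, and by Chari--Moura \cite{CM}, who indexed them by $\cP/\cQ$. This group is described by root lattices in \cite{KKOP}. Pairs of representations on which the $R$--matrix is rational up to a scalar are called rationally renormalisable in \cite{KKKO}. Our results show that every pair becomes so once scalars are replaced by central elements.

We borrow several ideas. The filtration by ideals in Section \ref{sec:gen} is modelled on those of Beck--Nakajima \cite{BN} and Chari--Ion \cite{CI}. Integrating the fields of $Y$ against test functions is the technique of \cite{GTL2,GTL3}. The Hopf algebra $\cH$ underlies the lattice vertex algebra of $\Xi$, and its bicharacters are those of Borcherds \cite{Bo}. Scalar equations of the type \eqref{eq:boot}, and their solution by Gamma functions, are familiar from factorised scattering theory \cite{ORW}.

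\subsection{Outline of the paper}

Section \ref{sec:reps} collects the facts we need about $\cC$. Section \ref{sec:gen} proves the generation theorem, and Section \ref{sec:centre} computes the centre. In Section \ref{sec:rational}, we construct $\sfR$ and classify constraints. Section \ref{sec:translation} deals with those which satisfy (T), and Section \ref{sec:qloop} with the quantum loop algebra.

\section{Finite--dimensional representations of the Yangian}\label{sec:reps}

\subsection{The Yangian}

We follow the conventions of \cite[\S2]{GTLW}. Let $(a_{ij})_{i,j\in\bI}$ be the Cartan matrix of $\g$, $d_i$ its symmetrising integers, $h_i$ the simple coroots and $\varpi_i$ the fundamental weights. Set $b_{ij}=d_ia_{ij}$ and $\hbar_i=d_i\hbar/2$. The algebra $Y$ is generated by the coefficients of
\[\xi_i(u)=1+\hbar\sum_{r\geq0}\xi_{i,r}u^{-r-1},\qquad
x_i^\pm(u)=\hbar\sum_{r\geq0}x^\pm_{i,r}u^{-r-1}.\]
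These series act on any $M\in\cC$ as rational functions. The $\xi_{i,r}$ generate a commutative subalgebra $Y^0$. The loop filtration $F_\bullet Y$ has $\gr Y=U(\g[t])$ and $F_0Y=U\g$. There is an anti--automorphism $\vartheta$ of $Y$ which fixes $\xi_{i,r}$ and exchanges $x^+_{i,r}$ with $x^-_{i,r}$.

The Hopf algebra automorphism $\tau_a$ replaces $u$ by $u-a$. It is polynomial in $a$, so $M(a)$ makes sense for $a$ in any commutative $\C$--algebra.

Let $B_i(w)$ be the coefficient of $u^{-1}$ in $e^{wu}\log\xi_i(u)$. By \cite[\S2.9]{GTL1},
\begin{equation}\label{eq:Bx}
[B_i(w),x^\pm_{j,n}]=\pm\frac{e^{b_{ij}\hbar w/2}-e^{-b_{ij}\hbar w/2}}{w}\sum_{p\geq0}x^\pm_{j,n+p}\frac{w^p}{p!}.
\end{equation}

\subsection{Loop weights and loop roots}\label{ss:weights}

Let $\cP$ and $\cP_+$ be the free abelian group and the free commutative monoid on $\{\omega_{i,a}\}_{i\in\bI,a\in\C}$. An element $\pi=\sum\pi_{i,a}\omega_{i,a}$ is determined by the functions
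\begin{equation}\label{eq:xi}
\xi_i^\pi(u)=\prod_a\left(\frac{u-a+\hbar_i}{u-a-\hbar_i}\right)^{\pi_{i,a}}.
\end{equation}
Let $T$ be the shift by $\hbar/2$, so that $T\omega_{i,a}=\omega_{i,a+\hbar/2}$ and $Tf(u)=f(u+\hbar/2)$. For $P=\sum n_kT^k$, we write $f^P=\prod_k(T^kf)^{n_k}$. Set $[n]=(T^n-T^{-n})/(T-T^{-1})$ and, following \cite{FR},
\[C_{ki}=\frac{[b_{ki}]}{[d_k]}\in\Z[T^{\pm1}],\qquad \alpha_{i,a}=\sum_kC_{ki}\,\omega_{k,a}.\]
Inspection of the possible values of $a_{ki}$ shows that
\begin{equation}\label{eq:degree}
C_{ii}=T^{d_i}+T^{-d_i},\qquad C_{ki}\in\sum_{|m|<d_i}\Z\,T^m\quad(k\neq i).
\end{equation}

Let $\ell=h^\vee\max_i d_i$, where $h^\vee$ is the dual Coxeter number. There is a symmetric matrix $(c_{ij})$ over $\Z[T^{\pm1}]$, invariant under $T\mapsto T^{-1}$, such that \cite[App.~A]{GTL3}
\begin{equation}\label{eq:c}
\sum_k[b_{ik}]\,c_{kj}=\delta_{ij}[\ell].
\end{equation}

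\subsection{The group $\Xi$}\label{ss:Xi}

Let $\cQ$ be the span of the $\alpha_{i,a}$, and $\Xi=\cP/\cQ$. Set $\nu(a)=\operatorname{Re}(2a/\hbar)$, and let $\cP_0$ be the span of the $\omega_{i,a}$ with $-d_i<\nu(a)\leq d_i$.

\begin{lem}
We have $\cP=\cP_0\oplus\cQ$, so $\Xi$ is free. Moreover, $T^{2\ell}$ acts trivially on $\Xi$.
\end{lem}

\begin{proof}
Suppose that $\pm\nu(c)>d_i$. By \eqref{eq:degree}, the root $\alpha_{i,c\mp\hbar_i}$ expresses $\omega_{i,c}$ modulo $\cQ$ through generators $\omega_{k,c'}$ with $c'\in c+\frac\hbar2\Z$ and $|\nu(c')|<|\nu(c)|$. If $\nu(c)=-d_i$, the root $\alpha_{i,c+\hbar_i}$ does the same, with one further term $\omega_{i,c+2\hbar_i}\in\cP_0$. By induction, $\cP=\cP_0+\cQ$.

Let $\gamma=\sum n_{i,a}\alpha_{i,a}$ be a nontrivial combination. Among the indices with nonzero coefficient, let $(i,a)$ maximise $\nu(a)+d_i$, and let $(k,b)$ minimise $\nu(b)-d_k$. Adding the inequalities $\nu(b)+d_k\leq\nu(a)+d_i$ and $\nu(b)-d_k\leq\nu(a)-d_i$ gives $\nu(b)\leq\nu(a)$. By \eqref{eq:degree}, both $\omega_{i,a+\hbar_i}$ and $\omega_{k,b-\hbar_k}$ occur in $\gamma$. If $\gamma$ were in $\cP_0$, we would get $\nu(a)\leq0<\nu(b)$, a contradiction.

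Finally, \eqref{eq:c} gives $(T^\ell-T^{-\ell})\omega_{j,a}=(T^{d_j}-T^{-d_j})\sum_kc_{jk}\alpha_{k,a}\in\cQ$.
\end{proof}

\subsection{Irreducible representations}\label{ss:irr}

We use the following facts.
\begin{enumerate}
\item[(a)] The irreducible objects of $\cC$ are the modules $L(\pi)$, $\pi\in\cP_+$, generated by a highest weight vector on which $\xi_i(u)$ acts by $\xi_i^\pi(u)$ \cite{D2}. We set $V_i=L(\omega_{i,0})$, so that $V_i(a)=L(\omega_{i,a})$.
\item[(b)] The joint eigenvalues of the $\xi_i(u)$ on $(M\otimes N)_\lambda$ are the products of their eigenvalues on $M_\mu$ and $N_{\lambda-\mu}$ \cite{Kn}.
\item[(c)] If $L,L'$ are irreducible, so is $L(a)\otimes L'$ for all but finitely many $a$ \cite{GW}.
\item[(d)] $\RR_{V_i,V_j}(s)=\rho_{ij}(s)\bR_{ij}(s)$, where $\rho_{ij}$ is the eigenvalue on the highest weight vector and $\bR_{ij}$ is rational \cite[Thm.~4]{D1}.
\end{enumerate}

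The next lemma is the first relation of the $T$--system.

\begin{lem}
Let $\pi=\omega_{i,a-\hbar_i}+\omega_{i,a+\hbar_i}$. Then $L(\pi-\alpha_{i,a})$ is a composition factor of $M=V_i(a-\hbar_i)\otimes V_i(a+\hbar_i)$.
\end{lem}

\begin{proof}
Let $\lambda$ be the highest weight of some $L(\pi')$. The dimension of $L(\pi')_{\lambda-\alpha_i}$ is the rank of the Hankel matrix formed by the eigenvalues of $\xi_{i,r+r'}$ on the highest weight vector. This rank is the number of poles of $\xi_i^{\pi'}$.

In particular, $V_i(b)_{\varpi_i-\alpha_i}$ is a line. The field $x_i^-(u)$ maps the highest weight vector to it with a single pole at $b+\hbar_i$, so by \eqref{eq:Bx} its loop weight is $\omega_{i,b}-\alpha_{i,b+\hbar_i}$. By (b), $M_{2\varpi_i-\alpha_i}$ has dimension $2$ and loop weights $\pi-\alpha_{i,a}$ and $\pi-\alpha_{i,a+2\hbar_i}$.

The function $\xi_i^\pi$ has one pole, so $L(\pi)$ accounts for only one of these two dimensions. Hence $M$ has a composition factor of highest weight $2\varpi_i-\alpha_i$. Since $\pi-\alpha_{i,a+2\hbar_i}\notin\cP_+$, it is $L(\pi-\alpha_{i,a})$.
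\end{proof}

\subsection{Standard modules}\label{ss:standard}

Let $\bp=(p_1,\dots,p_n)$, $n\geq0$, be a sequence of generators $p_k=\omega_{i_k,a_k}$ of $\cP$, and set $|\bp|=\sum p_k$. The corresponding \emph{standard module} is
\[\VV_\bp=V_{i_1}(a_1+x_1)\otimes\cdots\otimes V_{i_n}(a_n+x_n).\]
It is free over $\C[[\bx]]=\C[[x_1,\dots,x_n]]$. Its quotients by ideals of finite codimension in $\C[[\bx]]$ are objects of $\cC$, which we call \emph{truncations}. The quotient $V_\bp$ by the maximal ideal has $L(|\bp|)$ as a composition factor. When a second standard module $\VV_\br$ appears, its variables are called $y_l$.

Let $K\supset\C$ be a field. A \emph{natural operator} over $K$ is a family of elements of $\End(M_1\otimes\cdots\otimes M_m)\otimes K$ which is natural in each $M_j\in\cC$. It commutes with the maps between truncations and with multiplication by the $x_k$. It therefore acts on $\VV_\bp$ (for $m=1$) or on $\VV_\bp\otimes\VV_\br$ (for $m=2$) by a matrix with entries in $K[[\bx]]$ or $K[[\bx,\by]]$.

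\begin{lem}
The image of $Y$ in the endomorphisms of $V_{i_1}(x_1)\otimes\cdots\otimes V_{i_n}(x_n)$ spans the full matrix algebra over $\C(\bx)$. Consequently, a matrix which commutes with $Y$ on $\VV_\bp$, or on $\VV_\bp(s)\otimes\VV_\br$, is scalar.
\end{lem}

\begin{proof}
By (c), some specialisation of the $x_k$ is irreducible. Apply Burnside's theorem there, and note that the dimension of the span can only drop under specialisation. The second assertion follows because the shifts of the tensor factors are algebraically independent.
\end{proof}

\section{Generation by standard modules}\label{sec:gen}

\subsection{}\label{ss:gen}

The goal of this section is the following result.

\begin{thm}
Every object of $\cC$ is a subquotient of a finite direct sum of truncations of standard modules.
\end{thm}

A natural operator preserves direct sums, submodules and quotients, and is compatible with the induced maps. We therefore obtain the following corollary, which is used throughout the paper.

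\begin{cor}
Let $K_0\subset K$ be a $\C$--subspace. If a natural operator has entries in $K_0$ on all truncations, it has entries in $K_0$ on all objects of $\cC$. In particular, an identity between natural operators may be checked on standard modules.
\end{cor}

\subsection{Weyl modules}\label{ss:weyl}

Fix a dominant weight $\lambda=\varpi_{i_1}+\cdots+\varpi_{i_n}$. Set $D=\prod_k\dim V_{i_k}$, and let $\mathfrak{S}$ be the group of permutations of $\{1,\dots,n\}$ which preserve $k\mapsto i_k$. The global Weyl module $W(\lambda)$ is the $\g[t]$--module generated by a vector $v$ of weight $\lambda$, subject to $\mathfrak{n}_+[t]v=0$ and $(x_i^-)^{\lambda(h_i)+1}v=0$. The following is known.
\begin{enumerate}
\item[(W1)] The annihilator of $v$ in $U(\h[t])$ is the kernel of the surjection onto $\C[\bx]^{\mathfrak S}$ given by $h_it^r\mapsto\sum_{k:\,i_k=i}x_k^r$ \cite{CP,CFK}.
\item[(W2)] The quotient of $W(\lambda)$ by the submodule generated by $t\h[t]v$ has dimension $D$ \cite{FL,Na}.
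\end{enumerate}
In \cite{FL,Na}, this dimension is expressed through the fundamental representations of $\qloop$ for generic $q$. These have the same dimensions as the $V_i$ by \cite{GTL2}, since $Y$ does not depend on $\hbar\neq0$ up to isomorphism.

The algebra $U(\h[t])$ acts on $W(\lambda)$ on the right. By (W2) and the graded Nakayama lemma, there are homogeneous $\bar f_1,\dots,\bar f_D\in U(\g[t])$ such that
\begin{equation}\label{eq:nakayama}
W(\lambda)=\sum_{k=1}^D\bar f_k\,U(\h[t])\,v.
\end{equation}

\subsection{The ideal generated by an extremal weight}\label{ss:ideal}

Let $\Lambda$ be a finite set of dominant weights which contains all dominant weights below any of its elements. Let $Y_\Lambda$ be the quotient of $Y$ by the two--sided ideal generated by the annihilator in $U\g$ of the irreducible $\g$--modules with highest weights in $\Lambda$. Each object of $\cC$ is a module over some $Y_\Lambda$.

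Assume that $\lambda$ is maximal in $\Lambda$. Let $e\in Y_\Lambda$ be the projection onto the weight $\lambda$, and set
\[A=eY_\Lambda e,\qquad J=Y_\Lambda eY_\Lambda.\]
Then $Y_\Lambda/J=Y_{\Lambda\setminus\{\lambda\}}$. Consider the $Y_\Lambda$--module $\VV=V_{i_1}(x_1)\otimes\cdots\otimes V_{i_n}(x_n)$ over the polynomial ring $\C[\bx]$, and set $\cE=\End_{\C[\bx]}(\VV)$. The algebra $A$ acts on $e\VV\cong\C[\bx]$ through a homomorphism $\chi:A\to\C[\bx]$.

\begin{prop}\hfill
\begin{enumerate}
\item $\chi$ is an isomorphism of $A$ onto $\C[\bx]^{\mathfrak S}$.
\item There are $f_k,f'_l\in Y$, $1\leq k,l\leq D$, such that $J=\sum_{k,l}f_kAf'_l$, and the operators $f_kef'_l\in\cE$ are linearly independent over $\C[\bx]$. In particular, $J\to\cE$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
By maximality of $\lambda$, we have $x^+_{i,r}e=0$ and $(x^-_{i,0})^{\lambda(h_i)+1}e=0$. Filter $Y_\Lambda e$ by the subspaces $(F_mY)e$. The associated graded module is then a quotient of $W(\lambda)$. By the PBW theorem, $A=Y^0e$ and $A\cap(F_mY)e=(F_mY^0)e$.

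(1) The homomorphism $\chi$ sends $\xi_i(u)e$ to $\prod_{k:\,i_k=i}(u-x_k+\hbar_i)/(u-x_k-\hbar_i)$. Its image thus lies in $\C[\bx]^{\mathfrak S}$, and $\chi(\xi_{i,r}e)$ is $d_i\sum_{k:\,i_k=i}x_k^r$ plus terms of lower degree. By (W1), the composition
\[U(\h[t])v\twoheadrightarrow\gr A\longrightarrow\C[\bx]^{\mathfrak S}\]
is bijective. Hence so are $\gr\chi$ and $\chi$.

(2) Lift $\bar f_k$ to $f_k\in Y$. By \eqref{eq:nakayama} and induction on the filtration degree, $Y_\Lambda e=\sum_kf_kA$. The anti--automorphism $\vartheta$ descends to $Y_\Lambda$ and fixes $e$, so $eY_\Lambda=\sum_lAf'_l$ with $f'_l=\vartheta(f_l)$. This gives the formula for $J$.

By Lemma \ref{ss:standard}, the $\C(\bx)$--span of the image of $J$ is a nonzero ideal of the matrix algebra $\cE\otimes_{\C[\bx]}\C(\bx)$. It is therefore the whole algebra, which has dimension $D^2$. For $g\in A$, the element $f_kgf'_l$ acts by $\chi(g)f_kef'_l$. The $D^2$ operators $f_kef'_l$ thus span, and so form a basis. Injectivity follows from this and (1).
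\end{proof}

\subsection{Proof of Theorem \ref{ss:gen}}\label{ss:genproof}

A \emph{coefficient} of $M$ is a linear form on $Y$ which factors through $\End_\C(M)$. We show, by induction on $|\Lambda|$, that any coefficient $\phi$ of a finite--dimensional $Y_\Lambda$--module $M$ is a sum of coefficients of truncations. If $\Lambda$ is empty, $Y_\Lambda=0$ and there is nothing to prove.

Otherwise, keep the notation of \ref{ss:ideal}. Identify $A$ with $\C[\bx]^{\mathfrak S}$, and $J$ with an $A$--submodule of the finitely generated $A$--module $\cE$. The annihilator $\fa\subset A$ of $M$ has finite codimension, and $\phi$ vanishes on $\fa J=\sum f_k\,\fa\,f'_l$. By the Artin--Rees lemma, $J\cap\fa^m\cE\subset\fa J$ for some $m$. Hence $\phi|_J$ extends to a linear form on $\cE/\fa^m\cE$.

This form gives a coefficient $\psi$ of $\VV/\fa^m\VV$, which is a finite direct sum of truncations. The difference $\phi-\psi$ vanishes on $J$, and on the annihilator $I$ of $M\oplus\VV/\fa^m\VV$. It is therefore a coefficient of the finite--dimensional $Y_{\Lambda\setminus\{\lambda\}}$--module $Y_\Lambda/(I+J)$, and the induction hypothesis applies to it.

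The coefficients of $M$ form a finite--dimensional space. There is therefore a finite direct sum $S$ of truncations whose annihilator in $Y$ kills $M$. Thus $M$ is a quotient of a sum of copies of the image of $Y$ in $\End_\C(S)\cong S^{\oplus\dim S}$. \qed

\section{The centre}\label{sec:centre}

\subsection{The Harish-Chandra isomorphism}\label{ss:HC}

For a commutative monoid $G$, let $\cH(G)$ be the commutative $\C$--algebra generated by the coefficients of power series $e^\gamma(x)$, $\gamma\in G$, subject to
\[e^0(x)=1,\qquad e^{\gamma+\delta}(x)=e^\gamma(x)e^\delta(x).\]
It is a bialgebra in which each $e^\gamma(x)$ is group--like. The algebra $\cH(\cP_+)$ is the polynomial ring in the coefficients of the series $e^{\omega_{i,a}}(x)$. Since $\Xi$ is free, $\cH=\cH(\Xi)$ is a localisation of a polynomial ring, and its complex points form the group $\Hom(\Xi,\C[[x]]^\times)$. Write $e^\bp(\bx)=\prod_ke^{p_k}(x_k)$.

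The centre $Z$ consists of the natural operators in one variable over $\C$ which commute with $Y$. By Lemma \ref{ss:standard}, any $z\in Z$ acts on $\VV_\bp$ by a scalar $z_\bp\in\C[[\bx]]$. Theorem \ref{ss:B} has the following precise form.

\begin{thm}
There is a unique algebra isomorphism $Z\to\cH^*$, $z\mapsto\langle z,\cdot\rangle$, such that $z_\bp=\langle z,e^\bp(\bx)\rangle$ for all $\bp$. Moreover, for each $M\in\cC$ there is an element $\mathbf z_M\in\End_Y(M)\otimes\cH$ such that any $z\in Z$ acts on $M$ by $\langle z,\mathbf z_M\rangle$.
\end{thm}

\subsection{Construction of central elements}\label{ss:zphi}

\begin{prop}
For each homomorphism of additive groups $\varphi:\Xi\to\C[[x]]$, there is an element $z^\varphi\in Z$ such that $z^\varphi_\bp=\sum_k\varphi(p_k)(x_k)$ for all $\bp$.
\end{prop}

\begin{proof}
Let $\mathbb O=\prod_{a\in\C}\C[[u-a]]$. This ring contains $\C[u]$, and $T$ acts on it. Write $f(a+x)$ for the component of $f\in\mathbb O$ at $a$. Define natural operators by the finite sums
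\[\eta_i\{f\}=\sum_{a\in\C}\operatorname{Res}_{u=a}f(u)\,\xi_i'(u)\xi_i(u)^{-1},\qquad
x^\pm_j\{f\}=\sum_{a\in\C}\operatorname{Res}_{u=a}f(u)\,x^\pm_j(u).\]
We claim that, for all $f,g\in\mathbb O$,
\begin{equation}\label{eq:eta}
[\eta_i\{f\},x_j^\pm\{g\}]=\pm x^\pm_j\{g\cdot(T^{-b_{ij}}-T^{b_{ij}})f\}.
\end{equation}
Expanding in $w$, we have $\eta_i\{e^{wu}\}=-wB_i(w)$. For polynomial $f$ and $g$, the claim is therefore a restatement of \eqref{eq:Bx}. On a given module, both sides of \eqref{eq:eta} depend only on finite jets of $f$ and $g$ at finitely many points. The general case follows by interpolation.

Define $g_i\in\mathbb O$ by $g_i(a+x)=\varphi(\omega_{i,a})(x)$. Choose $f_i\in\mathbb O$ such that
\[(T^{-d_i}-T^{d_i})f_i=g_i.\]
This can be done recursively along each coset of $d_i\hbar\Z$. Set $z^\varphi=\sum_i\eta_i\{f_i\}$. This operator commutes with $Y^0$. Moreover,
\[\sum_i(T^{-b_{ij}}-T^{b_{ij}})f_i=\sum_iC_{ij}\,g_i,\]
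and the component of the right--hand side at $a$ is $\varphi(\alpha_{j,a})=0$. By \eqref{eq:eta}, $z^\varphi$ is central. Finally, $\eta_i\{f_i\}$ acts on the highest weight vector of $\VV_\bp$ by
\[\sum_{k:\,i_k=i}\bigl(f_i(a_k+x_k-\hbar_i)-f_i(a_k+x_k+\hbar_i)\bigr)=\sum_{k:\,i_k=i}g_i(a_k+x_k).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{ss:HC}}\label{ss:HCproof}

\emph{Step 1: symmetry.} After clearing denominators, $\flip\circ\bR_{ij}(a-b+x-y)$ is a nonzero homomorphism from $V_i(a+x)\otimes V_j(b+y)$ to the opposite tensor product. Any $z\in Z$ commutes with the resulting maps between standard modules, which are torsion free. Hence $z_\bp$ is unchanged when the $p_k$ and $x_k$ are permuted simultaneously. There is thus a unique linear form $\langle z,\cdot\rangle$ on $\cH(\cP_+)$ such that $z_\bp=\langle z,e^\bp(\bx)\rangle$.

\smallskip
\emph{Step 2: descent to $\cH$.} For $\pi,\pi'\in\cP_+$, write $\pi\sim\pi'$ if all the forms $\langle z,\cdot\rangle$ vanish on the ideal generated by the coefficients of $e^\pi(x)-e^{\pi'}(x)$. This is a congruence on the monoid $\cP_+$.

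Suppose that $V_\bp$ and $V_{\bp'}$ have a common composition factor $L$. For any $\br$, the module $L(x)\otimes\VV_\br$ is free over $\C[[x,\by]]$, and is a subquotient of both $V_\bp(x)\otimes\VV_\br$ and $V_{\bp'}(x)\otimes\VV_\br$. Comparing the actions of $z$ gives
\[\langle z,e^{|\bp|}(x)e^\br(\by)\rangle=\langle z,e^{|\bp'|}(x)e^\br(\by)\rangle.\]
Hence $|\bp|\sim|\bp'|$.

The dual of $V_i(a)$ is some $L(\pi)$, and the trivial representation is a composition factor of $V_i(a)\otimes L(\pi)$. Thus $\omega_{i,a}+\pi\sim0$, and $\cP_+/{\sim}$ is a group. By Lemma \ref{ss:irr}, the induced map $\cP\to\cP_+/{\sim}$ kills $\cQ$. Conversely, $\pi\sim\pi'$ implies that $\varphi(\pi)=\varphi(\pi')$ for every $\varphi$ as in \ref{ss:zphi}, so $\pi-\pi'\in\cQ$ since $\Xi$ is free. It follows that $\cP_+/{\sim}=\Xi$.

Consequently, $\cH$ is the quotient of $\cH(\cP_+)$ by the coefficients of the series $e^\pi(x)-e^{\pi'}(x)$ with $\pi\sim\pi'$. We obtain a map $Z\to\cH^*$. It is an algebra homomorphism because the $e^\bp(\bx)$ are group--like and their coefficients span $\cH$. It is injective by Corollary \ref{ss:gen}.

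\smallskip
\emph{Step 3: density.} For $\varphi$ as in \ref{ss:zphi}, we have
\[\sum_{m\geq0}\frac1{m!}\langle(z^\varphi)^m,e^\bp(\bx)\rangle=\prod_k\exp\varphi(p_k)(x_k),\]
and each coefficient of the sum converges. The right--hand side is the value of $e^\bp(\bx)$ at the point $\exp\varphi$ of $\Hom(\Xi,\C[[x]]^\times)$. Every point has this form, since $\Xi$ is free. An element of $\cH$ annihilated by $Z$ therefore vanishes at all points, and is zero. Hence $Z\to E^*$ is surjective for each finite--dimensional subspace $E\subset\cH$.

\smallskip
\emph{Step 4: surjectivity.} Let $\theta\in\cH^*$ and $M\in\cC$. By Theorem \ref{ss:gen}, $M$ is a subquotient of a finite direct sum $S$ of truncations. Let $E_S\subset\cH$ be the span of the finitely many coefficients of the $e^\bp(\bx)$ which survive in $S$. The action of $z\in Z$ on $S$, and so on $M$, depends only on the restriction of $\langle z,\cdot\rangle$ to $E_S$.

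By Step 3, we may choose $z$ which agrees with $\theta$ on $E_S$. Let $\theta_M$ be its action on $M$. Passing to $S\oplus S'$ shows that $\theta_M$ is independent of the choices and natural in $M$. The family $(\theta_M)$ is then an element of $Z$ which maps to $\theta$. The map $\theta\mapsto\theta_M$ factors through $E_S^*$, which gives $\mathbf z_M$. \qed

\subsection{Central operators in two variables}\label{ss:two}

Let $K\supset\C$ be a field. A bilinear form $\beta:\cH\otimes\cH\to K$ defines a natural operator $\widehat\beta_{M,N}=\beta(\mathbf z_M,\mathbf z_N)$, which commutes with $Y\otimes Y$. It acts on $\VV_\bp\otimes\VV_\br$ by the scalar $\beta(e^\bp(\bx),e^\br(\by))$. By Lemma \ref{ss:Xi} and Corollary \ref{ss:gen},
\begin{equation}\label{eq:period}
\widehat\beta_{M(\ell\hbar),N}=\widehat\beta_{M,N}.
\end{equation}

\begin{prop}\hfill
\begin{enumerate}
\item A natural operator which is scalar on every $\VV_\bp\otimes\VV_\br$ is equal to $\widehat\beta$ for a unique $\beta$.
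\item Let $b:\cP\times\cP\to K[[x,y]]^\times$ be bimultiplicative. There is a natural operator $\widehat b$ which acts on every $\VV_\bp\otimes\VV_\br$ by $\prod_{k,l}b(p_k,r_l)(x_k,y_l)$ if, and only if, $b$ descends to $\Xi\times\Xi$. In that case, $\widehat b$ is invertible and satisfies {\rm(C)}.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix a truncation $N$ of $\VV_\br$ and a $\C$--linear form on $\End(N)\otimes K$. Applying this form to the operator gives a natural operator in the first variable which is scalar on standard modules, and is therefore central. By Theorem \ref{ss:HC}, the coefficients of the given scalars satisfy every linear relation which holds among the coefficients of the $e^\bp(\bx)$ in $\cH$. The same is true in the second variable. These coefficients thus define $\beta$, and the operator is $\widehat\beta$ by Corollary \ref{ss:gen}.

(2) If $\widehat b$ exists, it is of the form $\widehat\beta$. Setting $x_k=x$ and $y_l=y$ gives $b(\pi,\pi')=\beta(e^\pi(x),e^{\pi'}(y))$ for $\pi,\pi'\in\cP_+$. Hence $b$ descends.

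Conversely, suppose that $b$ descends. For fixed $\br$, the assignment
\[e^\gamma(x)\mapsto\prod_lb(\gamma,r_l)(x,y_l)\]
defines an algebra homomorphism $\cH\to K[[\by]]$. The prescribed scalars therefore respect the relations of $\cH$ in the first variable, and likewise in the second. This defines $\beta$. The inverse of $\widehat b$ is the operator attached to $b^{-1}$, and (C) is clear on standard modules.
\end{proof}

\section{The rational $R$--matrix}\label{sec:rational}

\subsection{Natural intertwiners on standard modules}\label{ss:symbol}

Each coefficient of the identity $\tau_a\otimes\tau_b\,\RR(s)=\RR(s+a-b)$ is polynomial in $a,b$, so this identity also holds for formal shifts. By (C) and \ref{ss:irr}(d), $\RR$ acts on $\VV_\bp\otimes\VV_\br$ as a scalar times a matrix $\bR_{\bp,\br}$. Here, if $p_k=\omega_{i_k,a_k}$ and $r_l=\omega_{j_l,b_l}$, then $\bR_{\bp,\br}$ is the product of the matrices
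\[\bR_{i_kj_l}(s+a_k-b_l+x_k-y_l)\]
in the order prescribed by (C). It is invertible over $\C(s)[[\bx,\by]]$, fixes the highest weight vector, and inherits (I), (U), (T) and (YB) from $\RR$.

\begin{lem}
Let $X$ be a natural intertwiner over $K$.
\begin{enumerate}
\item $X$ acts on $\VV_\bp\otimes\VV_\br$ by $\kappa\,\bR_{\bp,\br}$, where $\kappa\in K[[\bx,\by]]$. If $X$ is meromorphic, it satisfies {\rm(YB)}.
\item If $X$ is a constraint, then $\kappa=\prod_{k,l}\sigma_X(p_k,r_l)(x_k,y_l)$. In particular, $X$ is determined by $\sigma_X$.
\item A meromorphic constraint with symbol $\sigma$ satisfies {\rm(U)} if
\begin{equation}\label{eq:unit}
\sigma(\pi,\pi')(s;x,y)\,\sigma(\pi',\pi)(-s;y,x)=1.
\end{equation}
It satisfies {\rm(T)} if there are functions $\sigma_{ij}(s)$ such that
\begin{equation}\label{eq:cov}
\sigma(\omega_{i,a},\omega_{j,b})=\sigma_{ij}(s+a-b+x-y).
\end{equation}
\end{enumerate}
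\end{lem}

\begin{proof}
The matrix $\bR_{\bp,\br}^{-1}X$ commutes with $Y$ on $\VV_\bp(s)\otimes\VV_\br$, so it is scalar by Lemma \ref{ss:standard}. The formula in (2) follows from (C). The remaining assertions are identities between natural operators. By Corollary \ref{ss:gen}, they reduce to the corresponding properties of $\bR_{\bp,\br}$ and to conditions on $\kappa$. For (YB), the scalars on the two sides are the same.
\end{proof}

\subsection{The symbol of the universal $R$--matrix}\label{ss:rho}

Let $\sigma$ be of the form \eqref{eq:cov}, with $\sigma_{ij}=\sigma_{ji}$. Since $C_{ki}$ is invariant under $T\mapsto T^{-1}$, each of the two equations \eqref{eq:boot} is equivalent to
\begin{equation}\label{eq:scalar}
\prod_k\sigma_{kj}^{\,C_{ki}}=\left(\frac{s+\hbar_j}{s-\hbar_j}\right)^{\delta_{ij}}\qquad(i,j\in\bI).
\end{equation}
The universal $R$--matrix is a constraint over $\C((s^{-1}))$. Its symbol $\rho$ is of the form \eqref{eq:cov}, with $\sigma_{ij}=\rho_{ij}$, and satisfies \eqref{eq:unit}.

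\begin{lem}
The series $\rho_{ij}$ are symmetric in $i,j$. They form the only solution of \eqref{eq:scalar} in $1+s^{-1}\C[[s^{-1}]]$.
\end{lem}

\begin{proof}
By \cite[\S7.4]{GTLW}, $\RR=\RR^+\RR^0\RR^-$, where $\RR^\pm$ fix any tensor product of two highest weight vectors. By \cite[\S6.6]{GTLW},
\[\log\RR^0(s)=\frac1{\ell^2\hbar^2}\sum_{i,j}c_{ij}\,T^\ell\,B_i(\partial_s)\otimes B_j(-\partial_s)\;g\!\left(\frac s{\ell\hbar}\right),\]
where $g(u)\in u^{-1}\C[[u^{-1}]]$ satisfies $g(u+1)-g(u)=-u^{-2}$. The series $B_k(w)$ acts on the highest weight vector of $V_i$ by $\delta_{ki}(e^{\hbar_iw}-e^{-\hbar_iw})/w$. Hence
\[\partial_s^2\log\rho_{ij}=\frac1{\ell^2\hbar^2}\,c_{ij}\,T^\ell\,(T^{d_i}-T^{-d_i})(T^{d_j}-T^{-d_j})\;g\!\left(\frac s{\ell\hbar}\right),\]
which is symmetric in $i,j$. Using \eqref{eq:c}, we get
\[\partial_s^2\sum_kC_{ki}\log\rho_{kj}=\delta_{ij}(T^{d_j}-T^{-d_j})(-s^{-2})=\delta_{ij}\,\partial_s^2\log\frac{s+\hbar_j}{s-\hbar_j}.\]
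This gives \eqref{eq:scalar}, since $\partial_s^2$ is injective on $s^{-1}\C[[s^{-1}]]$. For uniqueness, take the logarithm of the ratio of two solutions. Its leading coefficient is annihilated by the transposed Cartan matrix, and so vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{ss:A}(1)}\label{ss:construct}

Let $P_{ij}(s)$ be the sum of the terms of $\rho_{ij}(s)^{1/2}$ up to $s^{-n}$, and set $m_{ij}(s)=P_{ij}(s)/P_{ji}(-s)$. Then $m_{ij}$ is rational,
\[m_{ij}(s)\,m_{ji}(-s)=1,\qquad m_{ij}(s)=\rho_{ij}(s)+O(s^{-n-1}).\]
By Lemma \ref{ss:Xi}, there is a unique bimultiplicative map $\sigma$ which agrees with $\rho$ on $\cQ\times\cP$ and $\cP\times\cQ$, and is given on the generators of $\cP_0$ by
\[\sigma(\omega_{i,a},\omega_{j,b})=m_{ij}(s+a-b+x-y).\]
It satisfies \eqref{eq:unit}. By Lemma \ref{ss:rho}, it also satisfies \eqref{eq:boot}, and therefore takes values in $\C(s)[[x,y]]^\times$.

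The ratio $\rho/\sigma$ descends to $\Xi\times\Xi$. Let $\varrho$ be the operator attached to it by Proposition \ref{ss:two}, and set
\[\sfR=\RR\cdot\varrho^{-1}.\]
Since $\varrho$ commutes with $Y\otimes Y$ and satisfies (C), $\sfR$ is a constraint over $\C((s^{-1}))$ with symbol $\sigma$. By Lemma \ref{ss:symbol}, its entries on truncations lie in $\C(s)$. The entries of $\varrho-1$ on truncations lie in $s^{-n-1}\C[[s^{-1}]]$. By Corollary \ref{ss:gen}, both statements hold on all of $\cC$. Finally, (U) and (YB) follow from Lemma \ref{ss:symbol}. \qed

\subsection{Proof of Theorem \ref{ss:C}}

Let $X$ be a natural intertwiner over $K$. By Lemma \ref{ss:symbol}, $\sfR^{-1}X$ is scalar on standard modules, so it is equal to $\widehat\beta$ for a unique $\beta$. Together with Lemma \ref{ss:symbol}(1), this proves (2).

If $X$ is a constraint, then $\sfR^{-1}X$ is the operator $\widehat b$ with $b=\sigma_X/\sigma_\sfR$. By Proposition \ref{ss:two}, $b$ descends to $\Xi\times\Xi$. Hence $\sigma_X$ satisfies \eqref{eq:boot}, because $\sigma_\sfR$ does. Conversely, if $\sigma$ satisfies \eqref{eq:boot}, then $b=\sigma/\sigma_\sfR$ descends, and $\sfR\,\widehat b$ is a constraint with symbol $\sigma$. It is the only one, by Lemma \ref{ss:symbol}(2). \qed

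\section{Translation invariance}\label{sec:translation}

\subsection{Proof of Theorem \ref{ss:A}(2)}

Suppose that $X$ is an invertible, rational natural intertwiner which satisfies (T). Over $\C((s^{-1}))$, Lemma \ref{ss:symbol} and Proposition \ref{ss:two} give $X=\RR\,\widehat\beta$ for some $\beta$. Since $X$ and $\RR$ satisfy (T), so does $\widehat\beta$. By \eqref{eq:period}, the scalar $\widehat\beta_{V_i,V_j}(s)$ is then $\ell\hbar$--periodic. A periodic Laurent series in $s^{-1}$ is constant. It follows that every $\rho_{ij}$ is rational.

Let $D_{kj}\in\Z[T^{\pm1}]$ have as its coefficient of $T^m$ the order of $\rho_{kj}$ at $-m\hbar/2$. Equation \eqref{eq:scalar} gives $\sum_kC_{ki}D_{kj}=\delta_{ij}(T^{d_j}-T^{-d_j})$, and therefore
\[\det(C_{ki})\cdot\det(D_{kj})=\prod_j(T^{d_j}-T^{-d_j}).\]
By \eqref{eq:degree}, the extreme terms of $\det(C_{ki})$ are $T^{\pm\sum d_j}$. Comparing extreme terms shows that $\det(D_{kj})$ is a nonzero constant. Setting $T=1$ then shows that the Cartan matrix is singular, which is false. \qed

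\subsection{A unitary meromorphic braiding}\label{ss:unitary}

Let $F$ be a nonzero meromorphic solution of
\begin{equation}\label{eq:F}
\frac{F(s+\ell\hbar/2)}{F(s-\ell\hbar/2)}=\frac{s+\hbar/2}{s-\hbar/2},
\end{equation}
and set
\[\sigma_{ij}=F^{(T-T^{-1})[d_i][d_j]c_{ij}}.\]
By \eqref{eq:c}, the left--hand side of \eqref{eq:scalar} is $F^{\delta_{ij}(T^\ell-T^{-\ell})[d_j]}$. By \eqref{eq:F}, this equals the right--hand side. Theorem \ref{ss:C} therefore yields a meromorphic constraint $X^F$ with symbol \eqref{eq:cov}. It satisfies (T) and (YB) by Lemma \ref{ss:symbol}.

\begin{thm}
Set $u=s/\ell\hbar$ and $\epsilon=1/2\ell$, and let
\[F(s)=\frac{\Gamma(\frac12+\epsilon+u)\,\Gamma(\frac12+\epsilon-u)}{\Gamma(\frac12+u)\,\Gamma(\frac12-u)}.\]
Then $X^F$ satisfies {\rm(I)}, {\rm(C)}, {\rm(U)}, {\rm(T)} and {\rm(YB)}. For all $M,N\in\cC$, the function $X^F_{M,N}(s)$ is asymptotic to $\RR_{M,N}(s)$ as $s\to\infty$ in any closed sector which meets the line $\mathbb R\hbar$ only at $0$.
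\end{thm}

\begin{proof}
The function $F$ satisfies \eqref{eq:F} and is even. The exponent in the definition of $\sigma_{ij}$ changes sign under $T\mapsto T^{-1}$, so $\sigma_{ij}(-s)=\sigma_{ij}(s)^{-1}$. This gives \eqref{eq:unit}, and hence (U).

By Stirling's formula, $\sigma_{ij}$ has an asymptotic expansion in $1+s^{-1}\C[[s^{-1}]]$ in the given sectors. These expansions solve \eqref{eq:scalar}, so they are the $\rho_{ij}$ by Lemma \ref{ss:rho}. They hold in slightly larger sectors, and may therefore be differentiated termwise. By Lemma \ref{ss:symbol}, $X^F$ is asymptotic to $\RR$ on truncations. This passes to subquotients, and Theorem \ref{ss:gen} applies.
\end{proof}

\begin{rem}
The function $F^\uparrow(s)=\Gamma(\frac12+\epsilon+u)/\Gamma(\frac12-\epsilon+u)$ also solves \eqref{eq:F}, and $X^{F^\uparrow}$ is the function $\RR^\uparrow$ of \cite{GTLW}. Indeed, their ratio is of the form $\widehat\beta$, and is $\ell\hbar$--periodic by (T) and \eqref{eq:period}. It tends to $1$ as $u\to+\infty$ along any horizontal line, so it is $1$. In the same way, $F^\uparrow(-s)$ gives $\RR^\downarrow$.
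\end{rem}

\section{The quantum loop algebra}\label{sec:qloop}

\subsection{}\label{ss:qloop}

Assume that $\hbar\notin\mathbb Q$, and set $q=e^{\pi\iota\hbar}$, where $\iota=\sqrt{-1}$. Let $\cC_q$ be the category of finite--dimensional representations of $\qloop$ of type $1$. Choose a set $\Pi\subset\C$ of representatives for $\C/\Z$ which is stable under $\pm\hbar/2$. Define $\cP_\Pi,\cQ_\Pi$ and $\Xi_\Pi$ as in \ref{ss:weights}--\ref{ss:Xi}, using only the $\omega_{i,a}$ and $\alpha_{i,a}$ with $a\in\Pi$. The map $a\mapsto e^{2\pi\iota a}$ identifies $\cP_\Pi$ with the lattice of loop weights of $\qloop$.

Constraints on $\cC_q$ are defined as before, with $s$ replaced by a multiplicative parameter $\zeta$. The universal $R$--matrix of $\qloop$ gives a constraint $\mathscr R$ over $\C((\zeta))$, which satisfies the multiplicative forms of (T) and (YB) \cite[Ch.~9]{EFK}.

\begin{thm}\hfill
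\begin{enumerate}
\item The centre of $\cC_q$ is isomorphic to $\cH(\Xi_\Pi)^*$.
\item There is a constraint on $\cC_q$ which is rational in $\zeta$, satisfies {\rm(U)} and {\rm(YB)}, and differs from $\mathscr R$ by a factor commuting with $\qloop\otimes\qloop$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{ss:qloop}}

Let $\cC_\Pi\subset\cC$ consist of the modules whose composition factors have highest weights in $\cP_\Pi$. It is closed under subquotients and tensor products. By \cite{GTL2}, there is an equivalence $\mathsf\Gamma:\cC_\Pi\to\cC_q$ which is the identity on underlying vector spaces and preserves weight spaces. The commuting fields of $\qloop$ act on $\mathsf\Gamma(M)$ by $\lim_{n\to\infty}\xi_i(u+n)\cdots\xi_i(u-n)$, regarded as functions of $e^{2\pi\iota u}$.

In \ref{ss:genproof}, the points of $\operatorname{Spec}(A/\fa)$ are highest weights of composition factors of $M$. The proof given there thus shows that an object of $\cC_\Pi$ is a subquotient of a sum of truncations of modules $\VV_\bp$ with all $a_k\in\Pi$. For such $\bp$, set
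\[\VV^q_\bp=\bigotimes_k\mathsf\Gamma(V_{i_k}(a_k))(e^{2\pi\iota x_k}).\]
For suitable $a_k\in\Pi$, the module $V_\bp$ is irreducible. The specialisation of $\VV^q_\bp$ at $\bx=0$ then has the same dimension as its composition factor $\mathsf\Gamma(V_\bp)$, and is irreducible as well. Lemma \ref{ss:standard} therefore holds for $\qloop$.

For any $\bp$, the modules $\mathsf\Gamma(\VV_\bp)$ and $\VV^q_\bp$ have the same rank and the same highest weight. The second is irreducible over the fraction field of $\C[[\bx]]$, so the two are isomorphic over that field. This has three consequences.
\begin{itemize}
\item $\mathsf\Gamma(\VV_\bp)$ embeds in $\VV^q_\bp$. By the Artin--Rees lemma, its truncations are subquotients of those of $\VV^q_\bp$. Hence Theorem \ref{ss:gen} holds in $\cC_q$.
\item A central element acts on the two modules by the same scalar. Hence Proposition \ref{ss:zphi} holds in $\cC_q$.
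\item The two modules have the same trace function, so their specialisations at $\bx=0$ have the same composition factors. Hence Lemma \ref{ss:irr} holds in $\cC_q$.
\end{itemize}
On a pair of fundamental representations, the intertwiners over $\C((\zeta))$ form a line which is defined over $\C(\zeta)$. This gives the analogue of \ref{ss:irr}(d). Apart from Lemma \ref{ss:Xi} and the existence of duals, these are the only facts used in \ref{ss:HCproof} and \ref{ss:two}. The results of those sections thus hold in $\cC_q$, and (1) follows.

Let $\rho$ now denote the symbol of $\mathscr R$. It depends on $\zeta,x,y$ through $\zeta e^{2\pi\iota(x-y)}$. Take $\pi$ as in Lemma \ref{ss:irr}, and let $N$ be a fundamental representation with highest weight $p$. The module $L=L(\pi-\alpha_{i,a})$ is a composition factor of two tensor products of fundamental representations, with highest weights $\pi$ and $\pi-\alpha_{i,a}$. By (C), $\mathscr R_{L,N}$ becomes rational after division by either $\rho(\pi,p)$ or $\rho(\pi-\alpha_{i,a},p)$, taken at $x=y=0$. Hence $\rho$ is rational on $\cQ_\Pi\times\cP_\Pi$. By the same argument, it is rational on $\cP_\Pi\times\cQ_\Pi$.

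The construction of \ref{ss:construct}, with $m_{ij}=1$, now gives a rational constraint $\sfR$ which differs from $\mathscr R$ by a central factor, and so satisfies (YB). Its symbol is $1$ on pairs of elements of $\cP_0\cap\cP_\Pi$. By Proposition \ref{ss:two}, the ratio of the symbols of any two constraints descends to $\Xi_\Pi\times\Xi_\Pi$, so this normalisation determines $\sfR$. The family $\flip\circ\sfR_{N,M}(\zeta^{-1})^{-1}\circ\flip$ is a rational constraint with the same normalisation. It is therefore equal to $\sfR$, which is (U). \qed

\end{document}
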